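\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=27mm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\Di}{Div}
\DeclareMathOperator{\Cof}{Cof}
\newcommand{\R}{\mathbf R}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ph}{\varphi}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\Fa}{\mathfrak a}
\newcommand{\Fe}{\mathfrak e}
\newcommand{\Bn}{\mathbf n}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CS}{\mathcal S}
\newcommand{\CV}{\mathcal V}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
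\numberwithin{equation}{section}

\begin{document}
\title[A viscous fluid and an undamped elastic body]{Global wellposedness of the free boundary problem for a viscous fluid and an undamped elastic body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global wellposedness, for small data, of the free boundary problem that couples the three-dimensional Navier--Stokes equations to a linearly elastic body without any damping. The body has an arbitrary smooth shape, obeys the vector wave equation or the Lam\'e system, and is either attached to a wall or freely immersed. A freely immersed Lam\'e body is required to be slightly compressed. We also prove that the fluid comes to rest, that the interface converges, and that the body approaches an equilibrium plus a pressure wave. We first fix the fluid domain by a harmonic extension. We then establish a linear estimate in which the dissipated quantities are in $L_2$ in time and the highest spatial derivatives are in $L_\infty$ in time. The contraction mapping principle solves a problem in which the rigid displacement of the body is truncated. Finally, an analysis of low time frequencies shows that the truncation is never active.
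\end{abstract}
\maketitle

\section{Introduction}
\subsection{The problem}
This paper studies the existence for all time, and the large-time behavior, of a viscous incompressible fluid in contact with an elastic body that dissipates no energy. Let $\Om\subset\R^3$ be a bounded smooth domain, divided by a smooth closed surface $\Ga\subset\Om$ into two connected open sets $\Om_f$ and $\Om_s$ with $\Ga=\pa\Om_f\cap\pa\Om_s$. We put $\Ga_f=\pa\Om_f\setminus\Ga$ and $\Ga_s=\pa\Om_s\setminus\Ga$, and assume $\Ga_f\ne\emptyset$. The unit normal $n$ on $\Ga$ points out of $\Om_s$. If $\xi$ is the displacement of the body and $Y=\mathrm{id}+\xi$, the fluid occupies $\Om_t=\Om\setminus Y(\overline{\Om_s},t)$. We seek $\xi$, a velocity $u$ and a pressure $\mathfrak p$ such that
\begin{equation}\label{FSI}
\left\{\begin{aligned}
\pa_tu+(u\cdot\nabla)u=\Di T(u,\mathfrak p),\quad \di u&=0&&\text{in }\Om_t,\\
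\rho_s\pa_t^2\xi-\Di\Si(\xi)&=0&&\text{in }\Om_s,\\
u\circ Y=\pa_t\xi,\quad (T(u,\mathfrak p)\circ Y)(\Cof\nabla Y)n&=\Si(\xi)n&&\text{on }\Ga,\\
u=0\ \text{ on }\Ga_f,\quad \xi&=0&&\text{on }\Ga_s,\\
(u,\xi,\pa_t\xi)|_{t=0}&=(u_0,\xi_0,\xi_1).
\end{aligned}\right.
\end{equation}
Here $T(u,\mathfrak p)=\nu D(u)-\mathfrak pI$, $D(u)=\nabla u+(\nabla u)^\top$, the constants $\nu,\rho_s$ are positive, and $\Cof$ is the cofactor matrix. The elastic stress is one of
\[
\Si(\xi)=\nabla\xi\quad\text{(wave law)},\qquad
\Si(\xi)=\mu_sD(\xi)+\lambda_s(\di\xi)I\quad\text{(Lam\'e law)},
\]
where $\mu_s>0$ and $2\mu_s+3\lambda_s>0$. We distinguish three cases:
\begin{enumerate}[(A)]
\item the body is attached to a wall ($\Ga_s\neq\emptyset$), with either law;
\item the body is freely immersed ($\Ga_s=\emptyset$), with the wave law;
\item the body is freely immersed, with the Lam\'e law.
\end{enumerate}

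Our choice of time exponent resembles that of Saito and Shibata \cite{SS}. They treat a bottomless viscous ocean, where solutions decay only polynomially. They take the time exponent $p$ of the solution class independent of the space exponent, and so large that slowly decaying quantities belong to $L_p$ in time. Maximal regularity then controls the highest derivatives, and a separate estimate supplies the terms of lower order.

In \eqref{FSI} some quantities need not decay at all, so we go to the endpoint $p=\infty$. Maximal $L_\infty$ regularity is false for the heat equation. It does hold for \eqref{FSI} without its inertial terms, because the interface then evolves under an operator of order zero. The inertial terms are of lower order in space, and we obtain them from energy identities for time derivatives. Every error term in these identities contains two dissipated factors, which are in $L_2$ in time. Hence no decay rate is needed.

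\subsection{Summary of main results}
The compatibility conditions and the size $\ep$ of the data are defined in Subsection \ref{ss:def}. The initial compression of the body is
\[
\vartheta=1-|Y(\Om_s,0)|/|\Om_s|.
\]

\begin{theo}[global wellposedness]\label{th:1}
There are $\ep_0,K>0$ with the following property. Let the data be compatible and of size $\ep\le\ep_0$, and in case {\rm(C)} let $\vartheta\ge K\ep^2$. Then \eqref{FSI} has a global strong solution, which is unique among small solutions.
\end{theo}

An \emph{equilibrium} is a displacement $\xi_\infty$ that solves \eqref{FSI} with $u=0$ and a constant pressure. A \emph{pressure mode} of $\xi_\infty$ is a function $\phi\ne0$ such that, for some $\omega>0$ and $b\in\R$,
\[
-\Di\Si(\phi)=\rho_s\omega^2\phi\ \text{ in }\Om_s,\qquad \phi=0\ \text{ on }\pa\Om_s,\qquad
\Si(\phi)n=b\Cof(I+\nabla\xi_\infty)n\ \text{ on }\Ga.
\]
Then $\xi_\infty+\phi\cos\omega t$ solves \eqref{FSI} exactly, with $u=0$ and a spatially constant, oscillating pressure. A superposition of such oscillations is called a \emph{pressure wave}.

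\begin{theo}[large-time behavior]\label{th:2}
For the solution of Theorem \ref{th:1}, the fluid velocity tends to zero, the interface converges, and $\xi(t)$ approaches the sum of an equilibrium and a pressure wave.
\end{theo}

A ball has radial pressure modes. Thus the exponent $p=\infty$ cannot be lowered in general.

The hypothesis in case (C) says that the body is under positive ambient pressure. It holds near every equilibrium $\xi=\alpha x$ with small $\alpha<0$. The sign matters because the Lam\'e law is not frame indifferent: at fixed volume, an infinitesimal rotation raises the energy of a compressed body and lowers that of an expanded one. We do not settle case (C) for $\vartheta<K\ep^2$, a range that includes $\xi_0=0$. Cases (A) and (B) need no such hypothesis.

\subsection{Previous work and our approach}
Coutand and Shkoller \cite{CS} proved local wellposedness of \eqref{FSI} for an immersed body. Kukavica and Tuffaha \cite{KT}, Raymond and Vanninathan \cite{RV}, and Boulakia, Guerrero, and Takahashi \cite{BGT} developed local theories with less regular data.

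Ignatova, Kukavica, Lasiecka, and Tuffaha \cite{I1} obtained global small solutions for the wave law after adding a friction term $\pa_t\xi$, a restoring term $\xi$, and a dissipative interface condition. They removed the last of these in \cite{I2}. Kukavica and O\.za\'nski \cite{KO} removed the restoring term in a flat geometry and kept the friction. These proofs give exponential decay and use it to control the Lagrangian map of the fluid.

Without friction, exponential decay is not available. Zhang and Zuazua \cite{ZZ} showed this already for a linear heat--wave system, and Avalos and Triggiani \cite{AT} identified undamped modes of the linear fluid--structure system. Disser and Luckas \cite{DL} proved global existence and convergence to pressure waves for the undamped Navier--Stokes--Lam\'e system with the interface held fixed. We take the name pressure wave from them. To our knowledge, no global theorem was known for an undamped body with a moving curved interface. Case (B) is the model of \cite{I1,I2} with all three added terms removed.

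The harmonic extension and the initial flow below follow \cite{SS}. Time-differentiated energy identities and the penalization of the divergence are used as in \cite{CS}, and the pressure is integrated by parts in time as in \cite{CS,GT}. Testing against steady Stokes flows is the classical reciprocal identity. The new ingredients are the $L_\infty$ estimate of Section \ref{s:3} and the control of the drift in Section \ref{s:6}.

\section{Notation and main results}
\subsection{Notation and function spaces}
We write $\|\cdot\|_{k,f}$, $\|\cdot\|_{k,s}$ and $|\cdot|_\sigma$ for the norms of $H^k(\Om_f)$, $H^k(\Om_s)$ and $H^\sigma(\Ga)$, and put $\|\cdot\|_k=\|\cdot\|_{k,f}+\|\cdot\|_{k,s}$. The $L_2$ pairings on $\Om_f,\Om_s,\Om,\Ga$ are $(\cdot,\cdot)_f$, $(\cdot,\cdot)_s$, $(\cdot,\cdot)$, $\langle\cdot,\cdot\rangle$. The symbol $L_pH^k$ means $L_p$ in time with values in $H^k(\Om_f)$. Unless stated otherwise, constants depend only on the domains and the physical coefficients.

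Velocities always vanish on $\Ga_f$, and displacements on $\Ga_s$. Set $V=H^1_0(\Om)^3$ and
\[
\Fa(v,\ph)=\nu(D(v),\nabla\ph)_f,\qquad \Fe(\xi,\ph)=(\Si(\xi),\nabla\ph)_s .
\]
Let $\CK$ be the kernel of $\Fe$. It is $\{0\}$ in case (A), the constants in case (B), and the fields $a+Wx$ with $W^\top=-W$ in case (C). In the last two cases we put the origin at the centroid of $\Ga$. Given $\xi$, we write $z=\xi|_\Ga$, let $r\in\CK$ be the $L_2(\Ga)$-orthogonal projection of $z$, and set $z^\circ=z-r$ and $\xi^\circ=\xi-r$. The inequalities of Korn and Poincar\'e give
\begin{equation}\label{korn}
\Fa(v,v)\simeq\|v\|_{1,f}^2,\qquad \Fe(\xi,\xi)\simeq\|\xi^\circ\|_{1,s}^2 .
\end{equation}

Let $\CE z$ be the harmonic extension of $z$ to $\Om_f$. Let $\CH z$ be its extension to $\Om_s$ with $\Di\Si(\CH z)=0$. Both vanish on $\pa\Om$. The operator $\CN z=\Si(\CH z)n$ is symmetric, its kernel is $\CK$, and
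\[
\langle\CN z,\phi\rangle=\Fe(\xi,\CH\phi),\qquad \langle\CN z,z\rangle\simeq|z^\circ|_{1/2}^2\simeq|\CN z|_{-1/2}^2 .
\]
We also use the volume of the deformed body and its area-weighted normal,
\[
\CV(z)=\int_{\Om_s}\det(I+\nabla\CH z)\,dx,\qquad \Bn[z]=\Cof(I+\nabla\CH z)n .
\]
Neither depends on the choice of the extension. The Piola identity $\Di\Cof\nabla X=0$ gives
\[
\CV'(z)\phi=\langle\Bn[z],\phi\rangle=\int_{\Om_s}\Cof(I+\nabla\CH z):\nabla\CH\phi\,dx .
\]
Hence, if $|z_1|_{7/2},|z_2|_{7/2}\le1$, then
\begin{equation}\label{vol}
\begin{gathered}
|\Bn[z_1]-\Bn[z_2]|_{-1/2}\le C|z_1-z_2|_{1/2},\\
|\CV(z_1)-\CV(z_2)-\langle\Bn[z_2],z_1-z_2\rangle|\le C|z_1-z_2|_{1/2}^2 .
\end{gathered}
\end{equation}
In cases (B) and (C), $\CV$ and $\Bn$ are unchanged when a constant is added to $z$, and $\int_\Ga\Bn[z]=0$.

\subsection{Transformed problem in $\Om$}
Let $\eta=\CE z$, $X=\mathrm{id}+\eta$, $v=u\circ X$ and $\pi=\mathfrak p\circ X$. Put
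\[
J=\det\nabla X,\qquad A=\Cof\nabla X,\qquad D_\eta(v)=J^{-1}\{(\nabla v)A^\top+A(\nabla v)^\top\}.
\]
Then \eqref{FSI} becomes
\begin{equation}\label{T}
\left\{\begin{aligned}
J\pa_tv+(\nabla v)A^\top(v-\pa_t\eta)&=\Di\{(\nu D_\eta(v)-\pi I)A\}&&\text{in }\Om_f,\\
\rho_s\pa_t^2\xi&=\Di\Si(\xi)&&\text{in }\Om_s,\\
(\nu D_\eta(v)-\pi I)An&=\Si(\xi)n&&\text{on }\Ga,\\
A:\nabla v&=0&&\text{in }\Om_f,\\
v&=\pa_t\xi&&\text{on }\Ga.
\end{aligned}\right.
\end{equation}
Extend $v$ to $\Om_s$ by $v=\pa_t\xi$, so that $v(t)\in V$. Let $\rho=J$ in $\Om_f$ and $\rho=\rho_s$ in $\Om_s$. For a \emph{given} $\eta$ and for $U=(v,\pi,\xi)$, $F=(f,G,g)$, we write $\CL[\eta]U=F$ for the linear system
\begin{equation}\label{L}
\left\{\begin{aligned}
&(\rho\pa_tv,\ph)+\Fa(v,\ph)+\Fe(\xi,\ph)-(\pi,A:\nabla\ph)_f=(f,\ph)+(G,\nabla\ph)_f\quad(\ph\in V),\\
&A:\nabla v=g\ \text{ in }\Om_f,\qquad \pa_t\xi=v\ \text{ in }\Om_s .
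\end{aligned}\right.
\end{equation}
System \eqref{T} is $\CL[\eta]U=N(v,\eta)$ with $\eta=\CE z$, where
\[
N(v,\eta)=\big(-1_{\Om_f}(\nabla v)A^\top(v-\pa_t\eta),\ \nu D(v)-\nu D_\eta(v)A,\ 0\big).
\]
The Piola identity in $\Om_f$ reads
\begin{equation}\label{piola}
(1,A:\nabla\ph)_f=-\langle\Bn[\eta|_\Ga],\ph\rangle\qquad(\ph\in V).
\end{equation}

\subsection{Definition of solutions}\label{ss:def}
Write $\pi=c+\tilde\pi$, where $c(t)$ is the mean of $\pi$ over $\Om_f$. Set
\begin{align*}
e(t)&=\sum_{j=0}^2\big(\|\pa_t^jv\|_{4-j,f}+\|\pa_t^j\pi\|_{3-j,f}\big)+\|\pa_t^3v\|_{0,f}+\|\xi^\circ\|_{4,s}+\sum_{j=1}^4\|\pa_t^j\xi\|_{4-j,s},\\
d(t)&=\sum_{j=0}^3\|\pa_t^jv\|_{1,f}+\sum_{j=0}^2\|\pa_t^j\tilde\pi\|_{0,f},\qquad
\CX(U)=\|e\|_{L_\infty}+\|d\|_{L_2}.
\end{align*}

\begin{defi}
A \emph{global solution} is a solution $U$ of \eqref{T} on $(0,\infty)$ with the following properties. It has $\CX(U)<\infty$ and initial values $(v_0,\xi_0,\xi_1)$, where $v_0=u_0\circ X(0)$. The map equal to $X$ on $\Om_f$ and to $Y$ on $\Om_s$ has gradient within $1/2$ of $I$ in operator norm.
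\end{defi}

This map is the identity on $\pa\Om$, so it is a bi-Lipschitz homeomorphism of $\overline\Om$. Thus $(v,\pi)\circ X^{-1}$ and $\xi$ solve \eqref{FSI}.

\begin{defi}
The data are \emph{compatible and of size $\ep$} if there are polynomials
\[
v^P=\sum_{j=0}^3\frac{t^j}{j!}v_j,\qquad \pi^P=\sum_{j=0}^2\frac{t^j}{j!}\pi_j,\qquad \xi^P=\sum_{j=0}^4\frac{t^j}{j!}\xi_j
\]
with $\sum\|v_j\|_{4,f}+\sum\|\pi_j\|_{3,f}+\sum\|\xi_j\|_{4,s}\le\ep$ that satisfy the first three equations of \eqref{T} up to $O(t^3)$, the fourth up to $O(t^4)$, and the fifth exactly.
\end{defi}

These are the usual conditions of order three, and any solution that is smooth up to $t=0$ satisfies them. We have not optimized the regularity. For example, $u_0=0$ and arbitrary $\xi_0,\xi_1\in C_0^\infty(\Om_s)^3$ are compatible. In cases (B) and (C) they remain compatible when a small dilation $\alpha x$ is added to $\xi_0$.

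\subsection{Main results}
For functions of $t\in\R$, set
\begin{align*}
[\eta]&=\|\eta\|_{L_\infty H^4}+\sum_{j=1}^3\|\pa_t^j\eta\|_{L_\infty H^{5-j}}+\sum_{j=1}^4\|\pa_t^j\eta\|_{L_2H^1},\\
\CY(F)&=\sum_{j=0}^3\big(\|\pa_t^j(f,G)\|_{L_2L_2}+\|\pa_t^jf\|_{L_1(\R,L_2(\Om_s))}\big)+\sum_{j=0}^4\|\pa_t^jg\|_{L_1L_2}\\
&\quad+\sum_{j=0}^2\sup_t\big(\|\pa_t^jf\|_{2-j}+\|\pa_t^j(G,g)\|_{3-j,f}\big).
\end{align*}

\begin{theo}\label{th:lin}
There are $\de_0,C>0$ such that the following hold whenever $[\eta]\le\de_0$.
\begin{enumerate}[$(1)$]
\item If $F=0$ for $t<0$ and $\CY(F)<\infty$, then \eqref{L} has a unique solution with $U=0$ for $t<0$ and $\CX(U)<\infty$. It satisfies $\CX(U)\le C\CY(F)$.
\item If $U$ solves \eqref{L} on $(0,\infty)$ with $\CX(U)<\infty$, $v(0)=0$, $\xi(0)=0$ and $f=0$ in $\Om_s$, then
\[
\|e^{-t}v\|_{L_2H^1}\le C\|e^{-t}(f,G,g,\pa_tg)\|_{L_2L_2}.
\]
\end{enumerate}
\end{theo}

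The precise forms of Theorems \ref{th:1} and \ref{th:2} are as follows.

\begin{theo}\label{th:glob}
There are $\de,\ep_0,K,C>0$ with the following property. Let the data be compatible and of size $\ep\le\ep_0$, and in case {\rm(C)} let $\vartheta\ge K\ep^2$. Then there is a global solution with $\CX(U)\le C\ep$ and $\sup_t|r(t)|\le\de/2$. It is the only global solution with $\CX(U)+\sup_t|r(t)|\le\de$.
\end{theo}

\begin{theo}\label{th:asy}
For the solution of Theorem \ref{th:glob} there are an equilibrium $\xi_\infty$ and a pressure wave $\xi^\sharp$ of $\xi_\infty$ such that, as $t\to\infty$,
\[
\|v\|_{3,f}+\|\tilde\pi\|_{2,f}+|\xi-\xi_\infty|_3\to0,\qquad
\|\xi-\xi_\infty-\xi^\sharp\|_{1,s}+\|\pa_t\xi-\pa_t\xi^\sharp\|_{0,s}\to0 .
\]
In cases {\rm(B)} and {\rm(C)}, $\xi_\infty=a_\infty+\alpha x$ with $a_\infty\in\R^3$ and $(1+\alpha)^3=1-\vartheta$. If $\xi_\infty$ has no pressure mode, then $\xi^\sharp=0$.
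\end{theo}

Section \ref{s:3} proves maximal $L_\infty$ regularity for the problem without inertia. Section \ref{s:4} deduces Theorem \ref{th:lin}. Section \ref{s:5} solves the truncated nonlinear problem. Section \ref{s:6} removes the truncation and proves Theorems \ref{th:glob} and \ref{th:asy}.

\section{A quasi-static problem}\label{s:3}
In this section $v$ is defined on $\Om_f$ only, and we consider
\begin{equation}\label{Q}
\left\{\begin{aligned}
&\Fa(v,\ph)+\Fe(\xi,\ph)-(\pi,\di\ph)_f=(f,\ph)+(G,\nabla\ph)_f\quad(\ph\in V),\\
&\di v=g\ \text{ in }\Om_f,\qquad \pa_t\xi=v\ \text{ on }\Ga,\qquad \xi(0)=0 .
\end{aligned}\right.
\end{equation}

\begin{theo}\label{th:Q}
Let $k\in\{2,3,4\}$, and let $(v,\pi,\xi)\in C^1([0,T],H^k\times H^{k-1}\times H^k)$ solve \eqref{Q}. Then, with $C$ independent of $T$,
\[
\sup_{[0,T]}\big(\|v\|_{k,f}+\|\pi\|_{k-1,f}+\|\xi^\circ\|_{k,s}\big)\le C\sup_{[0,T]}\big(\|f\|_{k-2}+\|(G,g)\|_{k-1,f}+\|\xi^\circ\|_{1,s}\big).
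\]
\end{theo}

\subsection{Preliminaries}\label{ss:pre}
We use the following classical facts; see \cite{BF,SoS} for (1) and (2), and \cite{HW} for (3) and (4).
\begin{enumerate}[(1)]
\item On a bounded smooth domain, the divergence has a bounded right inverse from the functions in $L_2$ of mean zero to $H^1_0$.
\item For $k\ge1$, the Stokes problem
\[
\Fa(v,\ph)-(\pi,\di\ph)_f=(f,\ph)_f+(G,\nabla\ph)_f+\langle\kappa,\ph\rangle\quad(\ph\in V),\qquad \di v=g
\]
has a unique solution, and
\[
\|v\|_{k,f}+\|\pi\|_{k-1,f}\le C\big(\|f\|_{\max(k-2,0),f}+\|(G,g)\|_{k-1,f}+|\kappa|_{k-3/2}\big).
\]
The Dirichlet problem for the Stokes system has the same regularity, under the usual flux condition and with $\pi$ of mean zero.
\item The Dirichlet problem for $\Di\Si$ in $\Om_s$ is uniquely solvable and gains two derivatives.
\item Let $\CS\kappa=v|_\Ga$, where $v$ is the solution in (2) with $f=G=g=0$. Then $\CS$ and $\CN$ are classical pseudodifferential operators on $\Ga$, of orders $-1$ and $1$.
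\end{enumerate}
In (4) we have $\langle\kappa,\CS\kappa\rangle=\Fa(v,v)$. By (1), every $\phi\in H^{1/2}(\Ga)^3$ with $\langle\phi,n\rangle=0$ has a solenoidal extension to $\Om_f$. Testing with this extension gives $|\langle\kappa,\phi\rangle|\le C\|v\|_{1,f}|\phi|_{1/2}$. Therefore
\begin{equation}\label{Scoer}
|\kappa|_{-1/2}^2\le C\big(\langle\kappa,\CS\kappa\rangle+\langle\kappa,n\rangle^2\big).
\end{equation}

\subsection{Proof of Theorem \ref{th:Q}}
Let $b$ be the supremum on the right side of the asserted estimate. Write $\xi=\CH z+\xi'$. Then $\xi'$ has zero boundary values and $-\Di\Si(\xi')=f$, so $\|\xi'\|_{k,s}\le Cb$. The pair $(v,\pi)$ solves the Stokes problem with $\kappa=-\CN z-\Si(\xi')n$. Hence
\begin{equation}\label{ODE}
\pa_tz+\CS\CN z=h,\qquad |h|_{k-1/2}\le Cb .
\end{equation}
By (2) and (3), it suffices to show $|z^\circ|_{k-1/2}\le Cb$. We already have $|z^\circ|_{1/2}\le Cb$, and so \eqref{ODE} gives $|\pa_tr|\le Cb$.

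Put $\Lambda=(1-\Delta_\Ga)^{(k-1)/2}$ and $y=\Lambda z^\circ$. Then
\[
\pa_ty+\CS\CN y=\Lambda h-\Lambda\pa_tr+[\CS\CN,\Lambda]z^\circ .
\]
The principal symbol of $\Lambda$ is scalar, so the commutator has order $k-2$. The right side is therefore bounded in $H^{1/2}(\Ga)$ by $C(b+|z^\circ|_{k-3/2})$. Also
\[
|\langle\CN y,n\rangle|=|\langle y,\CN n\rangle|\le C|z^\circ|_{k-3/2}.
\]
Pair the equation with $\CN y$ and use \eqref{Scoer}. For $E=\langle\CN y,y\rangle\simeq|\CN y|_{-1/2}^2$ and some $c_1>0$, we obtain
\[
E'+c_1E\le C\big(b^2+|z^\circ|_{k-3/2}^2\big).
\]
The projection onto $\CK$ is a smoothing operator, so $|z^\circ|_{k-1/2}^2\le C(E+b^2)$. By interpolation, $|z^\circ|^2_{k-3/2}\le\theta E+C_\theta b^2$ for every $\theta>0$. Thus $E'+\frac{c_1}2E\le Cb^2$. Since $E(0)=0$, the theorem follows.\qed

\section{Proof of Theorem \ref{th:lin}}\label{s:4}
Let $B$ be a smooth function of $\nabla\eta$ that vanishes at $0$, such as $A-I$ or $J-1$. The chain rule and the algebra property of $H^2$ and $H^3$ give
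\begin{equation}\label{coef}
\|B\|_{L_\infty H^3}+\sum_{i=1}^3\|\pa_t^iB\|_{L_\infty H^{4-i}}+\sum_{i=1}^4\|\pa_t^iB\|_{L_2L_2}\le C[\eta].
\end{equation}
In particular, $B$, $\pa_tB$ and $\pa_t^2B$ are bounded pointwise by $C\de_0$.

Extend a function on $\Om_f$ by a constant so that it has mean zero in $\Om$, and apply fact (1) of Subsection \ref{ss:pre}. This gives a right inverse of $\di:V\to L_2(\Om_f)$. By a Neumann series, $\ph\mapsto A:\nabla\ph$ has a right inverse $\mathcal R(t):L_2(\Om_f)\to V$, and $\mathcal R$ and $\pa_t\mathcal R$ are uniformly bounded.

In Steps 1 and 2 we assume that $U$ is $C^\infty$ in time with values in $H^4\times H^3\times H^4$ and vanishes for $t\le0$. There $\CX$ denotes its norm on a finite interval $(0,T)$, and $\CY=\CY(F)$.

\smallskip
\textbf{Step 1: Time derivatives.} Let
\[
\CX_0^2=\sum_{j=0}^3\Big(\sup_{(0,T)}\big(\|\pa_t^jv\|_0^2+\|\pa_t^j\xi^\circ\|_{1,s}^2\big)+\int_0^T\|\pa_t^jv\|_{1,f}^2\,dt\Big).
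\]
We show that
\begin{equation}\label{en}
\CX_0^2\le C(\CY+\de_0\CX)\CX .
\end{equation}
Differentiate \eqref{L} $j$ times in $t$ and take $\ph=\pa_t^jv$. This gives
\begin{equation}\label{id}
\begin{aligned}
&\frac12\frac d{dt}\big\{(\rho\pa_t^jv,\pa_t^jv)+\Fe(\pa_t^j\xi,\pa_t^j\xi)\big\}+\Fa(\pa_t^jv,\pa_t^jv)\\
&\quad=\big(\tfrac12(\pa_tJ)\pa_t^jv-[\pa_t^j,J]\pa_tv,\ \pa_t^jv\big)_f+(\pa_t^jf,\pa_t^jv)+(\pa_t^jG,\nabla\pa_t^jv)_f\\
&\qquad+([\pa_t^j,A]\pi,\nabla\pa_t^jv)_f+(\pa_t^j\pi,h_j)_f,
\end{aligned}
\end{equation}
where $h_j=\pa_t^jg-[\pa_t^j,A]:\nabla v$.

Let $j\le3$. By \eqref{coef} and $H^1\subset L_4$, the first term on the right is at most $C\de_0d^2$. The next two terms have time integral at most $C\CY\CX$. For $j=3$ we write
\[
\int_0^t(\pa_t^3\pi,h_3)_f=(\pa_t^2\pi,h_3)_f(t)-\int_0^t(\pa_t^2\pi,\pa_th_3)_f ,
\]
and note that $\|h_3\|_{0,f}\le C(\CY+\de_0\CX)$. After this, all terms containing $g$ are at most $C\CY\CX$.

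The remaining terms are bounded by integrals
\[
\int_0^T\!\!\int_{\Om_f}|\pa_t^l\pi|\,|\pa_t^iA|\,|\nabla\pa_t^{i'}v|,\qquad l\le2,\quad 1\le i\le4,\quad i'\le3,\quad l+i+i'\le6 .
\]
The last two factors are always in $L_2L_2$. This settles the case $l\le1$, because $\pi$ and $\pa_t\pi$ are bounded pointwise. For $l=2$ it also settles the contribution of the mean $\pa_t^2c$.

It remains to treat $\pa_t^2\tilde\pi$, which is in $L_2L_2$, with $i+i'\le4$. Either $i\le2$, and then $\pa_t^iA$ is bounded pointwise, or $i'\le1$, and then $\nabla\pa_t^{i'}v$ is. In every case the integral is at most $C\de_0\CX^2$. With \eqref{korn}, this proves \eqref{en}.

\smallskip
\textbf{Step 2: The pressure and the spatial derivatives.} Let $j\le2$. Test the differentiated equation with $\ph\in H^1_0(\Om_f)^3$ such that $\di\ph=\pa_t^j\tilde\pi$ and $\|\ph\|_{1,f}\le C\|\pa_t^j\tilde\pi\|_{0,f}$. The mean of $\pa_t^j\pi$ drops out by \eqref{piola}. The commutator $[\pa_t^j,A]\pi$ contains only $\pi$ and $\pa_t\pi$, so its $L_2L_2$ norm is at most $C\de_0\CX$. Hence
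\[
\|\pa_t^j\tilde\pi\|_{L_2L_2}\le C(\CX_0+\CY+\de_0\CX).
\]

Next, $\pa_t^jU$ solves \eqref{Q} with the data
\[
\pa_t^j(f-\rho\pa_tv),\qquad \pa_t^j(G+\pi(A-I)),\qquad \pa_t^j(g-(A-I):\nabla v).
\]
Apply Theorem \ref{th:Q} with $k=4-j$ and use \eqref{coef}. We obtain
\begin{multline*}
\sup\big(\|\pa_t^jv\|_{4-j,f}+\|\pa_t^j\pi\|_{3-j,f}+\|\pa_t^j\xi^\circ\|_{4-j,s}\big)\\
\le C\sup\big(\|\pa_t^{j+1}v\|_{2-j,f}+\|\pa_t^{j+2}\xi\|_{2-j,s}\big)+C(\CX_0+\CY+\de_0\CX).
\end{multline*}
For $1\le i\le3$, the rigid part $\pa_t^ir$ is bounded by $C\CX_0$.

We use the last inequality for $j=2,1,0$, in this order. For $j=2$, its right side is controlled by $\CX_0$. For $j=1$, the fluid term comes from the case $j=2$ and the solid term from $\CX_0$. For $j=0$, both terms come from the preceding cases. Thus $\CX\le C(\CX_0+\CY+\de_0\CX)$. Together with \eqref{en}, this gives
\begin{equation}\label{apriori}
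\CX\le C\CY
\end{equation}
for small $\de_0$, with $C$ independent of $T$.

\smallskip
\textbf{Step 3: Smooth solutions.} Suppose that $\eta$ and $F$ are $C^\infty$ in time, with values in $H^4$ and $H^2\times H^3\times H^3$. In this step, constants may depend on $T$, $\eta$, $F$ and the number of derivatives.

Replace the constraint in \eqref{L} by $A:\nabla v+\sigma\pi=g$ with $\sigma>0$, and eliminate $\pi$. Apply the Galerkin method in $V$, with $\xi=\int_0^tv$. The approximations are smooth in time and vanish for $t\le0$. Differentiate their equation $j$ times and test with $\pa_t^jv$. Induction on $j$ and Gronwall's inequality then give a solution $v\in C^\infty([0,T],V)$.

We need bounds independent of $\sigma$. Identity \eqref{id} holds with the additional term $\sigma\|\pa_t^j\pi\|_{0,f}^2$ on the left. Fix $j\ge1$, and put
\[
E=\sum_{i\le j}\Big(\|\pa_t^iv\|_0^2+\|\pa_t^i\xi^\circ\|_{1,s}^2+\int_0^t\|\pa_t^iv\|_{1,f}^2\Big),\qquad S=\sum_{i<j}\|\pa_t^iv\|_{1,f}^2 .
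\]
Testing the differentiated equations with $\mathcal R\pa_t^i\pi$, successively for $i<j$, gives
\[
\sum_{i<j}\|\pa_t^i\pi\|_{0,f}^2\le C(1+E+S).
\]
Moreover, $\|h_j\|_{0,f}^2\le C(1+S)$. Sum \eqref{id} over the orders up to $j$, and integrate $(\pa_t^j\pi,h_j)_f$ by parts in time. Young's inequality yields
\[
E\le C(1+S)+C\int_0^t(E+S).
\]
On the other hand, $S\le\theta E+C_\theta\int_0^tS$ for every $\theta>0$. Gronwall's inequality therefore bounds $E+S$, and with it the pressure, uniformly in $\sigma$. Letting $\sigma\to0$, we get a solution of \eqref{L} that is $C^\infty$ in time with values in $V\times L_2\times H^1$.

For the spatial regularity, replace $\di$ by $A:\nabla$ in fact (2) of Subsection \ref{ss:pre}. By a Neumann series, this problem is uniquely solvable for $1\le k\le4$, and its solution operator is smooth in $t$. Let $\CS(t)$ be the corresponding analogue of $\CS$.

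Suppose that $k\in\{2,3,4\}$ and that $\pa_tv$ is smooth in time with values in $H^{k-2}$ on both sides of $\Ga$. As in \eqref{ODE}, $\pa_tz+\CS(t)\CN z$ is then smooth with values in $H^{k-1/2}(\Ga)$. The operator $\CS(t)\CN$ is bounded on both $H^{1/2}(\Ga)$ and $H^{k-1/2}(\Ga)$. By uniqueness for this linear ordinary differential equation, $z$ is smooth with values in $H^{k-1/2}(\Ga)$. Hence $U$ is smooth with values in $H^k\times H^{k-1}\times H^k$. By induction we reach $k=4$, so \eqref{apriori} applies.

\smallskip
\textbf{Step 4: General data.} Convolve $\eta$ and $F$ in time with a mollifier supported in $t\ge0$. This increases neither $[\eta]$ nor $\CY(F)$, and the coefficients $J$ and $A$ converge uniformly. The solutions of Step 3 satisfy \eqref{apriori} for every $T$. A weak-star limit of them is the solution required in assertion (1).

\smallskip
\textbf{Step 5: Assertion (2) and uniqueness.} Let $\psi=\mathcal Rg$. Then
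\[
\|\psi\|_1+\|\pa_t\psi\|_1\le C\|(g,\pa_tg)\|_{0,f}.
\]
Test \eqref{L} with $e^{-2t}(v-\psi)$, which removes the pressure, and integrate over $(0,\infty)$. Integration by parts in time gives
\begin{multline*}
\int_0^\infty e^{-2t}\big\{(\rho v,v)-\tfrac12((\pa_tJ)v,v)_f+\Fe(\xi,\xi)+\Fa(v,v)\big\}dt\\
=\int_0^\infty\Big[e^{-2t}\big\{\Fa(v,\psi)+\Fe(\xi,\psi)+(f,v-\psi)_f+(G,\nabla(v-\psi))_f\big\}-\big(v,\pa_t(e^{-2t}\rho\psi)\big)\Big]dt .
\end{multline*}
Assertion (2) follows from \eqref{korn} and Young's inequality. If $F=0$, the identity gives $v=0$ in $\Om$, hence $\xi=0$. Testing with $\mathcal R\pi$ then gives $\pi=0$.\qed

\section{The truncated problem}\label{s:5}
The norm $\CX$ does not bound the rigid displacement $r$, so we truncate it. For small $\de>0$, choose a smooth map $\beta:\CK\to\CK$ with $\beta(r)=r$ for $|r|\le\de$ and $|\nabla^j\beta|\le C\de^{1-j}$ for $0\le j\le4$. Put $z^\beta=z^\circ+\beta(r)$.

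\subsection{Initial flow}
Let $\chi_0\in C_0^\infty(-2,2)$ equal $1$ on $[-1,1]$. Define $U^0$ on $\R$ by
\[
\xi^0=\chi_0\xi^P,\qquad \pi^0=\chi_0\pi^P,\qquad v^0=\pa_t\Big\{\chi_0\Big(\CE(\xi_0|_\Ga)+\int_0^tv^P\Big)\Big\}\ \text{ in }\Om_f ,
\]
and let $\eta^0=\CE(\xi^0|_\Ga)$. Then $v^0=\pa_t\xi^0$ on $\Ga$ and $\CX(U^0)\le C\ep$.

Insert $U^0$ into the first four equations of \eqref{T}. The residuals are smooth in time, supported in $[-2,2]$, and of size $C\ep$ in $H^2$, $H^2$, $H^{5/2}(\Ga)$ and $H^3$, respectively. A boundary term $\langle\kappa,\ph\rangle$ equals $(G,\nabla\ph)_f+(\Di G,\ph)_f$ if $Gn=-\kappa$, and $G\in H^3$ can be chosen to depend linearly on $\kappa$. In this way we obtain a triple $R$ with
\[
\CL[\eta^0]U^0=N(v^0,\eta^0)+R .
\]
By compatibility, the first two components of $R$ are $O(t^3)$ and the third is $O(t^4)$. Therefore
\begin{equation}\label{res}
\CY(1_{t>0}R)\le C\ep .
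\end{equation}

\subsection{Construction of solutions}
\begin{theo}\label{th:tr}
There is $M>0$ with the following property. If $\de$ is small and $M\ep\le\de/2$, then there is $U$ on $\R$ with $U=U^0$ for $t\le0$, $\CX(U)\le M\ep$, and
\begin{equation}\label{TR}
\CL[\eta]U=N(v,\eta)+1_{t<0}R,\qquad \eta=\CE z^\beta .
\end{equation}
\end{theo}

\begin{proof}
For a fluid velocity $\bar v$ equal to $v^0$ for $t\le0$, put $\bar z=\int_{-\infty}^t\bar v|_\Ga$ and $\bar\eta=\CE\bar z^\beta$. Let $\mathcal Z$ be the set of such $\bar v$ with
\[
\sum_{j=0}^2\|\pa_t^j\bar v\|_{L_\infty H^{4-j}}+\sum_{j=0}^3\|\pa_t^j\bar v\|_{L_2H^1}+\sup_t|\bar z^\circ|_{7/2}\le M'\ep,
\]
where $M'$ is a large constant and $M'\ep\le\de$. It contains $v^0$. By weak compactness, it is complete for the distance $\|e^{-t}(\bar v_1-\bar v_2)\|_{L_2H^1}$.

\textbf{Step 1: Invariance.} For $\bar v\in\mathcal Z$, the chain rule gives $[\bar\eta]\le C\de$. If $M'$ is large, then also $\bar\eta=\eta^0$ for $t\le0$. We claim that
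\begin{equation}\label{NL}
\CY(N(\bar v,\bar\eta))\le C\de M'\ep .
\end{equation}

The second component of $N$ has the form $B\nabla\bar v$, with $B$ as in \eqref{coef}. Consider $\pa_t^iB\,\nabla\pa_t^{i'}\bar v$ with $i+i'\le3$. If $i\le2$, the first factor is bounded pointwise and the second is in $L_2L_2$. If $i=3$, the roles are reversed.

The first component is treated in the same way. Indeed, $\pa_t^i(\bar v-\pa_t\bar\eta)$ is bounded pointwise by $C\de$ for $i\le2$, and has $L_2L_2$ norm at most $C\de$ for $i=3$. The supremum norms in $\CY$ follow because $H^3$ is an algebra and $H^2$ multiplies $H^k$ for $k\le2$. This proves \eqref{NL}.

Define $U=U^0+\tilde U$, where $\tilde U$ is the solution from Theorem \ref{th:lin} (1) of
\[
\CL[\bar\eta]\tilde U=N(\bar v,\bar\eta)-N(v^0,\eta^0)-(\CL[\bar\eta]-\CL[\eta^0])U^0-1_{t>0}R .
\]
The right side vanishes for $t<0$. With bars and superscripts referring to $\bar\eta$ and $\eta^0$, we have
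\[
(\CL[\bar\eta]-\CL[\eta^0])U^0=\big(1_{\Om_f}(\bar J-J^0)\pa_tv^0,\ -\pi^0(\bar A-A^0),\ (\bar A-A^0):\nabla v^0\big).
\]
This triple has compact support in time, so its $\CY$ norm is at most $C\de\ep$ by \eqref{coef}. With \eqref{res} and \eqref{NL}, we get
\[
\CX(U)\le C(1+\de M')\ep .
\]
Choose first $M'$ large and then $\de$ small. Then $\Phi:\bar v\mapsto v|_{\Om_f}$ maps $\mathcal Z$ into itself, and $\CX(U)\le M\ep$ for a fixed $M\ge M'$.

\textbf{Step 2: Contraction.} For $\bar v_1,\bar v_2\in\mathcal Z$ and $t>0$, we have
\begin{equation}\label{diff}
\CL[\bar\eta_1](U_1-U_2)=N(\bar v_1,\bar\eta_1)-N(\bar v_2,\bar\eta_2)-(\CL[\bar\eta_1]-\CL[\bar\eta_2])U_2 .
\end{equation}
Call the right side $(f,G,g)$, and put $w=\bar v_1-\bar v_2$. The functions $\nabla v_2$, $\pa_tv_2$, $\nabla\pa_tv_2$, $\pi_2$, $\bar v_i$, $\nabla\bar v_i$, $\pa_t\bar\eta_i$ and $\nabla\pa_t\bar\eta_i$ are bounded pointwise by $C\de$. Hence
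\begin{align*}
\|(f,G,g,\pa_tg)\|_{0,f}&\le C\de\big(\|w\|_{1,f}+\|\bar\eta_1-\bar\eta_2\|_{1,f}+\|\pa_t(\bar\eta_1-\bar\eta_2)\|_{1,f}\big)\\
&\le C\de\Big(\|w\|_{1,f}+\int_0^t\|w\|_{1,f}\Big).
\end{align*}
In the second line we used $|\nabla^2\beta|\,|\pa_t\bar r_i|\le C$. By Theorem \ref{th:lin} (2) and Young's convolution inequality, $\Phi$ has Lipschitz constant at most $C\de$. For small $\de$ it has a fixed point, which solves \eqref{TR}.
\end{proof}

The computation of Step 2 applies also to two global solutions of \eqref{T} with the same data and with $\CX+\sup|r|\le\de$. It shows that they coincide. This proves the uniqueness in Theorem \ref{th:glob}.

\section{Proof of Theorems \ref{th:glob} and \ref{th:asy}}\label{s:6}
We fix a small $\de$ and let $U$ be given by Theorem \ref{th:tr}. Let $T_*\in(0,\infty]$ be the first positive time at which $|r|=\de$. In case (A), $T_*=\infty$.

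On $[0,T_*)$ the truncation is inactive, so $U$ solves \eqref{T}. By \eqref{piola},
\[
\frac d{dt}\CV(z)=\langle\Bn[z],v\rangle=-(1,A:\nabla v)_f=0 .
\]
Thus
\begin{equation}\label{cons}
\CV(z(t))=(1-\vartheta)|\Om_s|\qquad(0\le t<T_*).
\end{equation}
Set $d_0=d+\ep1_{[-2,0]}$ and $m=(1+t^2)^{-1}*d_0$. Then
\[
\|d_0\|_{L_2}+\|m\|_{L_2}+\|m\|_{L_\infty}\le C\ep,\qquad m(t)\to0\quad(t\to\infty).
\]

\subsection{Low time frequencies}
The body can oscillate freely only at its Dirichlet eigenfrequencies, and these stay away from zero. After averaging in time, it is therefore almost in equilibrium.

\begin{lemm}\label{le:low}
There is a function $\bar c(t)$ with $|\bar c|\le C\ep$ such that
\begin{equation}\label{low}
|\CN z+\bar c\,\Bn[z]|_{-1/2}\le Cm\qquad\text{on }[0,T_*).
\end{equation}
In cases {\rm(B)} and {\rm(C)}, the momentum $P_s=\rho_s\int_{\Om_s}\pa_t\xi\,dx$ satisfies $|P_s|\le Cm$.
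\end{lemm}

\begin{proof}
Let $\mathcal A=-\rho_s^{-1}\Di\Si$ with Dirichlet conditions on $\pa\Om_s$, and let $\omega_1^2>0$ be its first eigenvalue. Choose a real Schwartz function $\chi$ with $\int\chi=1$ whose Fourier transform has compact support in $(-\omega_1,\omega_1)$. For a Banach space valued function $h$, Fubini's theorem gives
\begin{equation}\label{avg}
\int_\R|\chi(t-t')|\,\|h(t')-h(t)\|\,dt'\le C\big((1+t^2)^{-1}*\|\pa_th\|\big)(t).
\end{equation}

The function $w=\xi-\CH z$ is bounded in $H^1_0(\Om_s)$. On $\R$ it satisfies
\[
(\pa_t^2+\mathcal A)w=-\pa_t\CH\pa_tz+f_s,
\]
where $f_s$ comes from $1_{t<0}R$. We have $\|\CH\pa_tz\|_{0,s}+\|f_s\|_{0,s}\le Cd_0$. The symbol $\hat\chi(\tau)(\mathcal A-\tau^2)^{-1}$ is smooth and compactly supported, with values in the bounded operators on $L_2(\Om_s)^3$. Hence $\chi*\pa_t\xi$ and $\chi*\pa_t^2\xi$ are convolutions of $\CH\pa_tz$ and $f_s$ with rapidly decreasing kernels. It follows that
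\begin{equation}\label{slow}
\|\chi*\pa_t\xi\|_{0,s}+\|\chi*\pa_t^2\xi\|_{0,s}\le Cm .
\end{equation}

Now test \eqref{TR} with the function equal to $\CH\phi$ in $\Om_s$ and to $\CE\phi$ in $\Om_f$. Every fluid term except the mean pressure is bounded by $Cd|\phi|_{1/2}$. By \eqref{piola}, for all $t\in\R$,
\begin{equation}\label{bal}
\big|\rho_s(\pa_t^2\xi,\CH\phi)_s+\langle\CN z+c\,\Bn[z^\beta],\phi\rangle\big|\le Cd_0|\phi|_{1/2}.
\end{equation}
Convolve with $\chi$, and put $\bar c=\chi*c$. We have $|\pa_tz|_{1/2}+|\pa_tz^\beta|_{1/2}\le Cd$. By \eqref{vol} and \eqref{avg}, we may replace $z$ and $z^\beta$ inside the convolution by their values at time $t$, with an error $Cm(t)|\phi|_{1/2}$. Then \eqref{slow} gives \eqref{low}.

In cases (B) and (C), take $\phi$ constant in \eqref{bal}. This gives $|\pa_tP_s|\le Cd_0$. By \eqref{avg} and \eqref{slow},
\[
|P_s|\le|P_s-\chi*P_s|+|\chi*P_s|\le Cm. \qedhere
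\]
\end{proof}

In case (A), set $a=0$. In cases (B) and (C), let $a(t)$ be the mean of $z(t)$ over $\Ga$.

\begin{lemm}\label{le:shape}
Let $\ep$ be small, and in case {\rm(C)} let $\vartheta\ge K\ep^2$ with $K$ large. There is an equilibrium $\CH z_*$ with $\CV(z_*)=(1-\vartheta)|\Om_s|$ such that $\zeta=z-a-z_*$ satisfies
\[
|\zeta|_{1/2}\le C\Theta m,\qquad |\zeta|_{7/2}\le C\ep^{1/2}\qquad\text{on }[0,T_*).
\]
Here $\Theta=1$ in cases {\rm(A)} and {\rm(B)}, $\Theta=1/\vartheta$ in case {\rm(C)}, and $C$ does not depend on $K$. In cases {\rm(B)} and {\rm(C)}, $z_*=\alpha x$ with $(1+\alpha)^3=1-\vartheta$.
\end{lemm}

\begin{proof}
Suppose that, for $i=1,2$,
\[
|z_i|_{7/2}\le1,\qquad |c_i|\le C\ep,\qquad |\CN z_i+c_i\Bn[z_i]|_{-1/2}\le m_i,
\]
and that $\CV(z_1)=\CV(z_2)$. Put $y=z_1-z_2$. By \eqref{vol}, $|\langle\Bn[z_i],y\rangle|\le C|y|_{1/2}^2$. Subtract the two relations and pair with $y$. This gives
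\begin{equation}\label{two}
|y^\circ|_{1/2}^2\le C\ep|y|_{1/2}^2+C(m_1+m_2)|y|_{1/2}.
\end{equation}

\emph{Case (A).} By \eqref{cons}, \eqref{low} and \eqref{two},
\[
|z(t)-z(t')|_{1/2}\le C(m(t)+m(t'))\qquad(t,t'\ge0).
\]
Thus $z(t)$ has a limit $z_*$, with $|z-z_*|_{1/2}\le Cm$ and $|z_*|_{7/2}\le C\ep$. Pairing \eqref{low} with $n$ shows that $\bar c$ converges. Hence $\CH z_*$ is an equilibrium.

\emph{Case (B).} For both laws, $\Si(x)=\gamma I$ with a constant $\gamma>0$. Thus $\alpha x$ is an equilibrium with pressure $-\gamma\alpha(1+\alpha)^{-2}$, and $|\alpha|\le C\ep$. Apply \eqref{two} with $z_1=z-a$ and $z_2=\alpha x$. Since $\zeta=\zeta^\circ$, the assertion follows.

\emph{Case (C).} Now $r=a+Wx$ and $\zeta=Wx+\zeta^\circ$, where $|\zeta^\circ|_{7/2}\le C\ep$. The same application of \eqref{two} gives, for every $\theta>0$,
\begin{equation}\label{C1}
|\zeta^\circ|_{1/2}\le(C\ep^{1/2}+\theta)|W|+C_\theta m .
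\end{equation}
It remains to estimate $W$. Write $\nabla\CH z=W+Q$, so that $|Q|\le C\ep$ pointwise. Then
\[
\det(I+W+Q)=1+\operatorname{tr}Q+\tfrac12|W|^2+O(\ep|W|+\ep^2).
\]
Integrate over $\Om_s$ and use \eqref{cons}. We obtain $|W|\le C\ep^{1/2}$. If $K$ is large, we also obtain
\[
\int_{\Om_s}\di\CH z\,dx\le-\vartheta|\Om_s|+C\ep^2\le-\tfrac12\vartheta|\Om_s| .
\]
Pair \eqref{low} with $x$. We have $\langle\CN z,x\rangle=\gamma\int_{\Om_s}\di\CH z$ and $\langle\Bn[z],x\rangle=3|\Om_s|+O(\ep^{1/2})$. Therefore $\bar c\ge2c_2\vartheta-Cm$ for some $c_2>0$.

At a time when $Cm\ge c_2\vartheta$, the bound $|\zeta|_{1/2}\le Cm/\vartheta$ is trivial. At any other time, $\bar c\ge c_2\vartheta$. We then pair \eqref{low} with $Wx$, which is annihilated by $\CN$. The skew part of $\Cof((1+\alpha)I+W)$ is $(1+\alpha)W$, so
\[
\langle\Bn[z],Wx\rangle=(1+\alpha)|\Om_s||W|^2+O(|W||\zeta^\circ|_{1/2}).
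\]
It follows that $|W|\le Cm/\vartheta+C|\zeta^\circ|_{1/2}$. Combining this with \eqref{C1}, for small $\theta$ and $\ep$, completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:glob}}
Only cases (B) and (C) remain, and we must bound the translation $a$ on $[0,T_*)$.

\smallskip
\textbf{Step 1: Test functions.} For $|a|\le C\de$, put $\eta^a=\CE(z_*+a)$, with cofactor matrix $A^a$. The form
\[
\Fa^a(v,\ph)=\nu(D_{\eta^a}(v)A^a,\nabla\ph)_f
\]
is symmetric and coercive. Let $e_1,e_2,e_3$ be the standard basis of $\R^3$. Let $\psi_i\in V$, equal to $e_i$ in $\Om_s$, and $\varpi_i$, of mean zero, solve
\[
A^a:\nabla\psi_i=0\ \text{ in }\Om_f,\qquad \Fa^a(\psi_i,\ph)=(\varpi_i,A^a:\nabla\ph)_f\quad(\ph\in H^1_0(\Om_f)^3).
\]
The flux condition holds because $\int_\Ga\Bn[z_*]=0$. This problem is a small perturbation of the Dirichlet problem for the Stokes system. Hence $(\psi_i,\varpi_i)$ is bounded in $H^3(\Om_f)\times H^2(\Om_f)$, together with its derivative in $a$. In particular, $\nabla\psi_i$ and $\varpi_i$ are bounded pointwise.

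For $\ph\in V$, the expression $\Fa^a(\ph,\psi_i)-(\varpi_i,A^a:\nabla\ph)_f$ depends only on $\ph|_\Ga$. We denote it by $\ell_i(a)\ph$. The matrix $\Xi(a)$ with entries $\ell_i(a)e_j=\Fa^a(\psi_j,\psi_i)$ is uniformly positive definite.

\smallskip
\textbf{Step 2: The balance of forces.} Test \eqref{T} with $\psi_i=\psi_i(a(t))$, and abbreviate
\[
\Upsilon=d\,(d+m+|\zeta|_{1/2}).
\]
By Lemma \ref{le:shape}, $\int_0^{T_*}\Upsilon\,dt\le C\Theta\ep^2$. We treat the terms one by one, using $\|\eta-\eta^a\|_{1,f}\le C|\zeta|_{1/2}$.
\begin{itemize}
\item The elastic term vanishes, since $\psi_i$ is constant in $\Om_s$.
\item The mean pressure drops out by \eqref{piola}. What remains of the pressure is $(\tilde\pi,(A-A^a):\nabla\psi_i)_f=O(\Upsilon)$.
\item The viscous term is $\Fa^a(v,\psi_i)+O(\Upsilon)$. Since $A:\nabla v=0$, it equals $\ell_i(a)\pa_tz+O(\Upsilon)$.
\item The convection term is $O(d^2)$, and $(\rho\pa_tv,\psi_i)=\frac d{dt}(\rho v,\psi_i)+O(d^2)$.
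\end{itemize}
Now $\pa_tz=\pa_ta+\pa_t\zeta$ and $|\pa_ta|\le Cd$. Setting $P_i=(\rho v,\psi_i)+\ell_i(a)\zeta$, we arrive at
\[
\Xi(a)\pa_ta+\pa_tP=O(\Upsilon).
\]
The part of $(\rho v,\psi_i)$ over $\Om_s$ is $P_s\cdot e_i$. By Lemma \ref{le:low},
\begin{equation}\label{P}
|P|\le C(\|v\|_{0,f}+m+|\zeta|_{1/2}).
\end{equation}
Thus $|\pa_ta||P|\le C\Upsilon$, and we conclude that
\begin{equation}\label{drift}
\frac d{dt}\big(a+\Xi(a)^{-1}P\big)=O(\Upsilon).
\end{equation}

\smallskip
\textbf{Step 3: Conclusion.} Integrate \eqref{drift}, and use \eqref{P} and Lemma \ref{le:shape}. This gives
\[
|r|\le C(\ep^{1/2}+\Theta\ep^2)\qquad\text{on }[0,T_*).
\]
In case (C), $\Theta\ep^2\le1/K$. Choose $K$ large and then $\ep_0$ small, so that the right side is at most $\de/2$. Then $T_*=\infty$, and $U$ solves \eqref{T} for all $t>0$. The bound on the gradients of $X$ and $Y$ follows from $H^4\subset W^1_\infty$. Uniqueness was proved in Section \ref{s:5}.\qed

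\subsection{Proof of Theorem \ref{th:asy}}
The functions $v$ and $\tilde\pi$ lie in $H^1(\R_+,L_2(\Om_f))$, so they tend to zero in $L_2(\Om_f)$. By Lemma \ref{le:shape}, $|\zeta|_{1/2}\to0$. In cases (B) and (C), \eqref{P} and \eqref{drift} show that $a(t)$ has a limit $a_\infty$; in case (A), put $a_\infty=0$. Set $\xi_\infty=\CH z_*+a_\infty$. Interpolation with the bound on $e(t)$ gives the first assertion.

The pressure modes of a given frequency, together with $0$, form a subspace of the corresponding eigenspace of $\mathcal A$. Choose an orthonormal basis $\{\phi_j\}$ of eigenfunctions, $\mathcal A\phi_j=\omega_j^2\phi_j$, that contains a basis of each of these subspaces. Put $y_j=(\xi-\xi_\infty,\phi_j)_s$. Green's formula gives
\[
\rho_s(y_j''+\omega_j^2y_j)=-\langle\Si(\phi_j)n,\ z-z_*-a_\infty\rangle .
\]

Suppose that $\phi_j$ is a pressure mode. The right side is then a multiple of $\langle\Bn[z_*],\zeta\rangle$. By \eqref{vol} and \eqref{cons} it is $O(|\zeta|_{1/2}^2)$, which is integrable in time. Hence there is a free oscillation $y_j^\sharp=A_j\cos\omega_jt+B_j\sin\omega_jt$ such that $y_j-y_j^\sharp$ and its derivative tend to zero.

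Suppose next that $\phi_j$ is not a pressure mode, and let $t_k\to\infty$. By the bound on $e(t)$, a subsequence of $\xi(t_k+\cdot)-\xi_\infty$ converges in $C^1_{\rm loc}(\R,H^2(\Om_s))$ to a function $w$ that is bounded in $H^4(\Om_s)$. It solves $\pa_t^2w+\mathcal Aw=0$ with $w=0$ on $\pa\Om_s$. By the first assertion and the stress condition in \eqref{T}, $\Si(w(t))n$ is a constant multiple of $\Bn[z_*]$ for each $t$.

The time averages of $w\cos\omega_jt$ and $w\sin\omega_jt$ over $(-T,T)$ converge in $L_2$ as $T\to\infty$, and hence in $H^2$. Their limits inherit the condition on the traction, so they are pressure modes or zero. Thus $w(t)$ is orthogonal to $\phi_j$ for all $t$. Since the sequence $t_k$ was arbitrary, $y_j\to0$ and $y_j'\to0$. For these $j$ we put $y_j^\sharp=0$.

Finally, the pairs $(\xi-\CH z,\pa_t\xi)$, $t\ge0$, form a relatively compact subset of $H^1_0(\Om_s)^3\times L_2(\Om_s)^3$. Their eigenfunction expansions therefore converge uniformly in $t$. Since also $\CH z\to\xi_\infty$ in $H^1(\Om_s)$, the series $\xi^\sharp=\sum_jy_j^\sharp\phi_j$ has finite energy, and the second assertion follows.\qed

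\end{document}
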